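\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cC{{\cal C}}
\def\cS{{\cal S}}
\def\e{\varepsilon}
\def\vp{\varphi}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newenvironment{Proof}{\noindent{\bf Proof:} }{\hfill$\Box$\bigskip}

\begin{document}
\title{The sharp constants in the K-divisibility theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
One often needs to split a function into pieces, each of which is constrained to lie in a prescribed smoothness class. The K-divisibility theorem of Brudnyi and Krugljak says that this can be done in every Banach couple, provided the classes are enlarged by an absolute constant. The best value of this constant has been an open problem, and the standing upper bound was $3+2\sqrt2$. We prove that the best value is the root $\rho=3.5911\ldots$ of the equation $\rho\ln\rho=\rho+1$. We also prove that the best constant is $e$ for couples of Banach lattices and $2$ for couples of Hilbert spaces. The first part of the paper treats a constrained decomposition problem for approximation classes, in which all three constants already appear. The second part passes from approximation classes to arbitrary couples.
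\end{abstract}

\section{Introduction}

The K-functional describes how well an element can be approximated when the size of the approximant in a second norm is kept under control. It generates the spaces of the real method of interpolation, and hence many of the classical smoothness and approximation spaces (see \cite{BL,BK}). Much of the general theory of these spaces rests on the K-divisibility theorem. The present paper determines the best constant in that theorem.

\subsection{K-divisibility}

Let $(X,Y)$ be a couple of real Banach spaces. The K-functional of $f\in X+Y$ is
\be
K(f,t):=\inf\{\|h\|_X+t\|g\|_Y:\ f=h+g\},\quad t>0.
\ee
For each $t$ it is a complete norm on $X+Y$, and all series below converge in this space. For each $f$, it belongs to the cone $\cC$ of nonnegative concave functions on $(0,\infty)$.

The {\it K-divisibility constant} $\gamma(X,Y)$ is the infimum of all $c$ with the following property. Whenever $f\in X+Y$ and $\phi_1,\phi_2,\ldots\in\cC$ satisfy
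\be
\label{hyp}
K(f,t)\le\sum_{n\ge1}\phi_n(t)<\infty,\quad t>0,
\ee
there are $f_n\in X+Y$ such that
\be
\label{concl}
f=\sum_{n\ge 1}f_n,\qquad K(f_n,t)\le c\,\phi_n(t),\quad t>0,\ n\ge1.
\ee
Brudnyi and Krugljak \cite{BK1,BK} proved that $\gamma(X,Y)$ is bounded by an absolute constant. We denote by
$$
\gamma_B,\qquad \gamma_L,\qquad \gamma_H
$$
the supremum of $\gamma(X,Y)$ over all Banach couples, over all couples of Banach lattices of measurable functions on a common measure space, and over all couples of Hilbert spaces, respectively.

\subsection{Known bounds}

Cwikel \cite{C1} showed that $\gamma_B\le 8$. Cwikel, Jawerth and Milman \cite{CJM} lowered this to
$$
\gamma_B\le 3+2\sqrt2=5.828\ldots,
$$
which, to our knowledge, has remained the best general bound. For lattices, Cwikel \cite{C2} proved $\gamma_L\le4$, following earlier work with Keich \cite{CK}.

The lower bounds that we know of in the literature are all smaller than $2$. Examples of Podogova and of Shvartsman give $\gamma_B\ge(3+2\sqrt2)/(1+2\sqrt2)=1.522\ldots$, and Ameur and Cwikel found Hilbert couples with constant $2/\sqrt3$. We refer to \cite{AC} for these results and for the history of the problem.

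\subsection{Constrained approximation}

Each $\phi\in\cC$ defines a model class $U(\phi):=\{f:\ K(f,\cdot)\le\phi\}$, and \eqref{concl} imposes the constraints $f_n\in c\,U(\phi_n)$. Constraints of this type were recently studied for Kolmogorov widths by DeVore, Petrova, Siegel and Wojtaszczyk \cite{DPSW}, who require a single approximant to stay in a fixed multiple of the model class.

Two of our estimates resemble those by which they enforce this constraint. For approximation classes, they use the fact that best approximants with errors $\sigma_n$ and $\sigma_k$ differ by at most $\sigma_n+\sigma_k$ (Theorem 6.2 in \cite{DPSW}). For interpolation spaces, they build the approximant from a minimizer of the K-functional. They then bound its own K-functional through the norm of $Y$ at small $t$ and through the norm of $X$ at large $t$ (Theorem 5.4 in \cite{DPSW}). We apply similar estimates to approximants at all scales at once, and we choose and average the scales so that nothing is lost in the constant. We obtain our lower bounds by realizing approximation classes as limits of couples.

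Some ingredients are borrowed. Telescoping sums of near minimizers come from the classical fundamental lemma of interpolation theory \cite{BL}. The reduction of K-divisibility to a strong form of that lemma is due to \cite{C1,CJM}. Averaging over the shifts of a geometric grid is a standard device in the design of algorithms, where the numbers $3.591\ldots$ and $e$ have appeared before \cite{KRT,GK,CKNY}. Keeping only the minimal points of a rounded set is familiar from multiobjective optimization \cite{PY}.

\subsection{The goals of this paper}

Let $\rho=3.5911\ldots$ be the root of $\rho\ln\rho=\rho+1$. Differentiation shows that
\be
\label{rho}
\rho=\min_{r>1}\frac{r+1}{\ln r},\qquad e=\min_{r>1}\frac{r}{\ln r},
\ee
and that the minima are attained at $r=\rho$ and $r=e$. Our main result is the following.

\begin{theorem}
\label{T:main}
We have
$$
\gamma_B=\rho,\qquad \gamma_L=e,\qquad \gamma_H=2.
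$$
Each of these suprema is unchanged if it is taken over finite dimensional couples only.
\end{theorem}

In \S\ref{S:approx}, we solve the corresponding problem for approximation classes. In \S\ref{S:elem}, we reduce the upper bounds to decompositions of a special form. These are constructed in \S\ref{S:upper} for Banach couples and lattices, and in \S\ref{S:Hilbert} for Hilbert couples. The lower bounds are proved in \S\ref{S:lower}.

\section{Decompositions in approximation classes}
\label{S:approx}

Let $\{0\}=X_0\subset X_1\subset\cdots$ be finite dimensional subspaces of a Banach space $X$, and let $E_n(f):={\rm dist}(f,X_n)_X$. We fix a non-increasing sequence $(\sigma_n)_{n\ge0}$ tending to zero, and write
$$
\alpha_k:=\sigma_{k-1}-\sigma_k,\quad k\ge1.
$$
If $f=\sum_kg_k$ with $g_k\in X_k$ and $\|g_k\|\le\alpha_k$, then $E_n(f)\le\sigma_n$ for all $n$. We begin with a converse. It shows in the simplest setting where $\rho$ comes from.

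\begin{theorem}
\label{T:approx}
If $E_n(f)\le\sigma_n$ for all $n\ge0$, then $f=\sum_{k\ge1}g_k$ with $g_k\in X_k$ and $\|g_k\|\le\rho\,\alpha_k$.
\end{theorem}

\begin{Proof}
Let $\vp_n\in X_n$ be a best approximant to $f$. For $s>0$, put $\vp(s):=\vp_n$, where $n$ is the first index with $\sigma_n\le s$. Then $\|f-\vp(s)\|\le s$, and $\vp(s)=0$ for $s\ge\sigma_0$. For $\sigma_k\le s<\sigma_{k-1}$, the difference $\vp(s)-\vp(\rho s)$ lies in $X_k$ and has norm at most $(1+\rho)s$. Hence
$$
g_k:=\frac1{\ln\rho}\int_{\sigma_k}^{\sigma_{k-1}}[\vp(s)-\vp(\rho s)]\,\frac{ds}s
$$
lies in $X_k$, and $\|g_k\|\le\frac{1+\rho}{\ln\rho}\alpha_k=\rho\alpha_k$. These elements add up to $f$, because
$$
\int_\eta^\infty[\vp(s)-\vp(\rho s)]\,\frac{ds}s=\int_\eta^{\rho\eta}\vp(s)\,\frac{ds}s\to f\ln\rho,\quad \eta\to0.
$$
\end{Proof}

The next lemma shows that $\rho$ cannot be lowered in Theorem \ref{T:approx}. It also provides the examples needed for lattices and Hilbert spaces.

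\begin{lemma}
\label{L:examples}
Let $m\ge2$ and $0<\delta\le1$. Put $\sigma_n:=e^{-\delta n}$ for $0\le n<m$, and $\sigma_m:=0$. For each $\kappa\in\{\rho,e,2\}$, there is a normed space $X$ with a basis $w_1,\dots,w_m$, and an $f\in X$, for which the following hold with $X_n:={\rm span}\{w_1,\dots,w_n\}$.

{\rm (i)} $E_n(f)\le\sigma_n$ for $0\le n\le m$.

{\rm (ii)} If $f=\sum_{k=1}^mg_k$ with $g_k\in X_k$ and $\|g_k\|\le c\,\alpha_k$, then
\be
\label{lower}
\delta(m-1)\le c\left(1+\frac{(m-1)(e^\delta-1)}{\kappa}\right).
\ee

\noindent
For $\kappa=e$, the norm is a lattice norm with respect to the basis. For $\kappa=2$, it is Euclidean.
\end{lemma}

\begin{Proof}
In each case, we exhibit a linear functional $L$ with
\be
\label{cert}
L(f)\ge\delta(m-1),\qquad \|L\|\le\frac1{\sigma_{m-1}},\qquad \|L|_{X_k}\|\le\frac1{\kappa\sigma_k},\quad 1\le k<m.
\ee
Since $\alpha_m=\sigma_{m-1}$ and $\alpha_k=(e^\delta-1)\sigma_k$ for $k<m$, applying $L$ to $f=\sum_kg_k$ then gives \eqref{lower}.

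\medskip\noindent
{\bf Case 1:} $\kappa=\rho$. We take $X=\R^m$, with unit vectors ${\bf e}_0,\dots,{\bf e}_{m-1}$, and
$$
\|y\|:=\sum_{i=0}^{m-1}\sigma_i|y_i|,\qquad f:={\bf e}_0,\qquad L(y):=\delta\sum_{i=0}^{m-1}(m-1-i)y_i.
$$
Let $w_n:={\bf e}_0-{\bf e}_n$ for $1\le n<m$, and $w_m:={\bf e}_0$. Then $\|f\|=\sigma_0$ and $\|f-w_n\|=\sigma_n$, which gives (i). The first relation in \eqref{cert} is clear, and the second follows from $s\le e^s$. If $y\in X_k$ with $k<m$, then $y_i=0$ for $i>k$ and $\sum_iy_i=0$. Therefore
$$
L(y)=\sum_{i\le k}\Big(\delta(k-i)-\frac1\rho\Big)y_i.
$$
By \eqref{rho}, we have $|s-1/\rho|\le e^s/\rho$ for all $s\ge0$. Taking $s=\delta(k-i)$, so that $e^s=\sigma_i/\sigma_k$, we obtain the third relation.

\medskip\noindent
{\bf Case 2:} $\kappa=e$. We take $X=\R^m$ with its standard basis, and
$$
\|y\|:=\sum_{k=1}^m\alpha_ky_k^*,\quad y_k^*:=\max_{i\le k}|y_i|,\qquad f:=(1,\dots,1),\qquad L(y):=\delta\sum_{i=1}^my_i.
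$$
Deleting the first $n$ coordinates of $f$ leaves a vector of norm $\sigma_n$, which gives (i). Also $L(f)=\delta m$. Let $y\in X_k$ with $k\le m$, and put $y_0^*:=0$. Summation by parts gives
$$
\|y\|=\sum_{n=0}^{k-1}(y_{n+1}^*-y_n^*)\,e^{-\delta n},\qquad |L(y)|\le\sum_{n=0}^{k-1}(y_{n+1}^*-y_n^*)\,\delta(k-n).
$$
Since $s\le e^{s-1}$, it follows that $|L(y)|\le e^{\delta k-1}\|y\|$. For $k<m$, this is the third relation in \eqref{cert}. For $k=m$, it implies the second, because $\delta\le1$.

\medskip\noindent
{\bf Case 3:} $\kappa=2$. We take the Euclidean space $\R^m$ with its standard basis, and
$$
f_k:=(\sigma_{k-1}^2-\sigma_k^2)^{1/2},\qquad L(y):=\frac12\sum_{k=1}^{m-1}(\sigma_k^{-2}-\sigma_{k-1}^{-2})^{1/2}y_k.
$$
Then $E_n(f)=\sigma_n$ and $L(f)=(m-1)\sinh\delta\ge\delta(m-1)$. The two norm bounds in \eref{cert} follow by telescoping.
\end{Proof}

\section{Elementary decompositions}
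\label{S:elem}

Every $\phi\in\cC$ is non-decreasing, and $\phi(t)/t$ is non-increasing. We call $\psi\in\cC$ {\it elementary} if $\psi(t)=\min(\alpha,\beta t)$, where $\alpha,\beta\in[0,\infty]$ are not both infinite.

Given nodes $0<t_1<\dots<t_M$, let $\cS$ be the space of functions
$$
S(t)=\sum_{j=1}^Md_j(S)\min(t,t_j).
$$
These are the continuous piecewise linear functions on $[0,\infty)$, with breakpoints at the nodes, which vanish at $0$ and are constant beyond $t_M$. The coefficient $d_j(S)$ is the drop of the slope at $t_j$. Let $\cS_+$ be the cone on which all $d_j\ge0$. For $\phi\in\cC$, we denote by $I\phi\in\cS$ the function that agrees with $\phi$ at the nodes. By concavity,
\be
\label{interp}
I\phi\in\cS_+,\qquad I\phi\le\phi.
\ee

The following lemma is a form of the known fact that couples of weighted $\ell_1$ spaces have K-divisibility constant one (see \cite{BK}). A proof is included in the Appendix.

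\begin{lemma}
\label{L:distribute}
Let $(\psi_i)$ be a countable family of elementary functions, and let $\phi_n\in\cC$ satisfy $\sum_i\psi_i\le\sum_n\phi_n<\infty$. Then there are $\theta_{in}\ge0$ such that
$$
\sum_n\theta_{in}=1\ \hbox{ for all } i,\qquad \sum_i\theta_{in}\psi_i\le\phi_n\ \hbox{ for all } n.
$$
\end{lemma}

We say that $f$ has an {\it elementary decomposition with constant $c$} if there are countably many $u_i\in X+Y$ and elementary functions $\psi_i$ such that
\be
\label{elem}
f=\sum_iu_i,\qquad K(u_i,\cdot)\le\psi_i,\qquad \sum_i\psi_i\le c\,K(f,\cdot).
\ee
The series for $f$ then converges absolutely.

\begin{cor}
\label{C:reduce}
If every $f\in X+Y$ has an elementary decomposition with constant $c$, then $\gamma(X,Y)\le c$.
\end{cor}

\begin{Proof}
Given \eqref{hyp}, we apply Lemma \ref{L:distribute} to the $\psi_i$ and the $c\phi_n$, and put $f_n:=\sum_i\theta_{in}u_i$. The double series converges absolutely, so $\sum_nf_n=f$. Moreover, $K(f_n,\cdot)\le\sum_i\theta_{in}\psi_i\le c\phi_n$.
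\end{Proof}

\section{Upper bounds for Banach couples and lattices}
\label{S:upper}

In Theorem \ref{T:approx}, only one quantity had to change geometrically from one approximant to the next, namely the error. For a couple there are two such quantities, $\|h\|_X$ and $\|g\|_Y$, and they may change at unrelated rates. We round both of them up to a grid, and keep only the decompositions that are minimal after rounding.

For $r>1$ and $a>0$, let $G:=\{0\}\cup\{ar^k:k\in\Z\}$. For $x\ge0$, let $\lceil x\rceil_G$ be the smallest element of $G$ that is at least $x$. We put
$$
\lambda:=\frac{r+1}{r-1}\ \hbox{ for a Banach couple},\qquad \lambda:=\frac r{r-1}\ \hbox{ for a couple of lattices}.
$$

\begin{lemma}
\label{L:grid}
For each $f\in X+Y$, $f\ne0$, there are countably many $u_k\in X+Y$ and elementary functions $\psi_k$ such that $f=\sum_ku_k$, $K(u_k,\cdot)\le\psi_k$, and
\be
\label{grid}
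\sum_k\psi_k(t)\le\lambda\Big(\big\lceil\|h\|_X\big\rceil_G+t\big\lceil\|g\|_Y\big\rceil_G\Big),\quad t>0,
\ee
for every decomposition $f=h+g$ with $h\in X$ and $g\in Y$.
\end{lemma}

\begin{Proof}
For $u\in X+Y$, we define
$$
|u|_0:=\sup_{t>0}K(u,t),\qquad |u|_1:=\sup_{t>0}K(u,t)/t.
$$
These quantities are subadditive and may be infinite. They do not exceed $\|u\|_X$ and $\|u\|_Y$, respectively, and $K(u,t)\le\min(|u|_0,t|u|_1)$.

\medskip\noindent
{\bf Step 1: Minimal pairs.} We call $(A,B)\in G\times G$ {\it admissible} if $f=h+g$ with $|h|_0\le A$ and $|g|_1\le B$. In that case $K(f,t)\le A+tB$. Thus, if $(A,B)$ is admissible for arbitrarily small $B$, then $|f|_0\le A$, and so $(A,0)$ is admissible. The same holds with the coordinates interchanged.

The only accumulation point of $G$ is $0$. Starting from any admissible pair, we can therefore first minimize $A$ with $B$ fixed, and then minimize $B$ with the new $A$ fixed. The result is minimal for the coordinatewise order. Hence every admissible pair lies above a minimal admissible pair.

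Two distinct minimal pairs differ in both coordinates, and in opposite directions. We order them by increasing first coordinate. If none of them has both coordinates positive, there are at most two. Otherwise, we start from such a pair. To its right the first coordinates increase along $G\setminus\{0\}$, and to its left the second coordinates do. In either case, the minimal pairs can be listed as $(A_k,B_k)$, $k\in\Lambda$, where $\Lambda$ is a nonempty interval of integers, and
\be
\label{geom}
A_k\le A_{k+1}/r,\qquad B_{k+1}\le B_k/r,\qquad k,k+1\in\Lambda.
\ee
We choose $f=h_k+g_k$ with $|h_k|_0\le A_k$ and $|g_k|_1\le B_k$.

If $\Lambda$ has a first element, we add one index before it, with $(h,g)=(0,f)$ and $(A,B)=(0,\infty)$. If $\Lambda$ has a last element, we add one index after it, with $(h,g)=(f,0)$ and $(A,B)=(\infty,0)$. If $\Lambda$ is unbounded below, then $K(h_k,1)\le A_k\to0$ as $k\to-\infty$. If it is unbounded above, then $K(g_k,1)\le B_k\to0$ as $k\to\infty$.

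\medskip\noindent
{\bf Step 2: Banach couples.} For consecutive indices $k,k+1$, including the added ones, we define
$$
u_k:=h_{k+1}-h_k=g_k-g_{k+1},\qquad \psi_k(t):=\min\big(A_k+A_{k+1},\ t(B_k+B_{k+1})\big).
$$
Then $\sum_ku_k=f$ and $K(u_k,\cdot)\le\psi_k$. Fix any $l\in\Lambda$. We bound $\psi_k$ by its first entry when $k<l$, and by its second entry when $k\ge l$. By \eqref{geom},
\be
\label{split}
\sum_k\psi_k(t)\le\Big(A_l+2\sum_{k<l}A_k\Big)+t\Big(B_l+2\sum_{k>l}B_k\Big)\le\frac{r+1}{r-1}(A_l+tB_l).
\ee
If $f=h+g$ with $h\in X$ and $g\in Y$, then the pair $(\lceil\|h\|_X\rceil_G,\lceil\|g\|_Y\rceil_G)$ is admissible. It lies above some $(A_l,B_l)$, and \eqref{grid} follows.

\medskip\noindent
{\bf Step 3: Lattices.} Now $K(\cdot,t)$, $|\cdot|_0$ and $|\cdot|_1$ are monotone with respect to the modulus. We may assume $f\ge0$, since the general case follows by decomposing $|f|$ and multiplying by ${\rm sign}\,f$. Replacing $h_k$ by $\min(|h_k|,f)$ increases neither $|h_k|$ nor $|g_k|$, so we may also assume $0\le h_k\le f$.

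Put $\tilde h_k:=\sup_{j\le k}h_j$. Then $0\le f-\tilde h_k\le g_k$ and $K(\tilde h_k,1)\le\sum_{j\le k}A_j$. Hence the elements $u_k:=\tilde h_{k+1}-\tilde h_k$ again add up to $f$. They satisfy $0\le u_k\le h_{k+1}$ and $u_k\le g_k$, so we can take $\psi_k(t):=\min(A_{k+1},tB_k)$. In place of \eqref{split}, we obtain
$$
\sum_k\psi_k(t)\le\sum_{k\le l}A_k+t\sum_{k\ge l}B_k\le\frac r{r-1}(A_l+tB_l),
$$
and we conclude as in Step 2.
\end{Proof}

The right side of \eqref{grid} is additive in the two rounded norms. This allows us to average over the position of the grid.

\begin{theorem}
\label{T:upper}
In any Banach couple, every $f\in X+Y$ has an elementary decomposition with constant $c$, for each $c>\rho$. In a couple of lattices, the same holds for each $c>e$. Consequently, $\gamma_B\le\rho$ and $\gamma_L\le e$.
\end{theorem}

\begin{Proof}
Let $f\neq 0$. We fix an integer $J\ge1$, and let $G_j$ be the grid with $a=r^{j/J}$, $0\le j<J$. For $x>0$, the numbers $\lceil x\rceil_{G_j}$ are, in some order, $y,yr^{1/J},\dots,yr^{(J-1)/J}$, where $y<r^{1/J}x$. Since $J(r^{1/J}-1)\ge\ln r$, we have
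\be
\label{average}
\frac1J\sum_{j=0}^{J-1}\lceil x\rceil_{G_j}\le r^{1/J}\,\frac{r-1}{\ln r}\,x,\quad x\ge0.
\ee
Let $u_k^j$ and $\psi_k^j$ be given by Lemma \ref{L:grid} for the grid $G_j$. The elements $u_k^j/J$ add up to $f$, and their K-functionals are bounded by $\psi_k^j/J$. By \eqref{grid} and \eqref{average},
$$
\sum_{j,k}\frac{\psi_k^j(t)}J\le r^{1/J}\,\frac{\lambda(r-1)}{\ln r}\big(\|h\|_X+t\|g\|_Y\big)
$$
whenever $f=h+g$. The left side does not depend on $h$ and $g$, so the last factor can be replaced by $K(f,t)$. We now take $r=\rho$ for a Banach couple and $r=e$ for a couple of lattices, and choose $J$ large. The theorem follows from \eqref{rho} and Corollary \ref{C:reduce}.
\end{Proof}

\section{Upper bounds for Hilbert couples}
\label{S:Hilbert}

For Hilbert couples, we argue by duality instead of telescoping. We treat finite dimensional couples first.

\subsection{Finite dimensional couples}

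Two Euclidean norms on the same finite dimensional space can be diagonalized simultaneously. We may thus assume that
$$
\|f\|_X=\|sf\|,\qquad \|f\|_Y=\|f\|,\qquad f\in\R^N.
$$
Here $\|\cdot\|$ is the standard Euclidean norm, $s=(s_i)$ has positive entries, and products are taken coordinatewise. The triangle inequality gives
\be
\label{Klow}
K(f,t)\ge\|\min(s,t)f\|.
\ee
In particular, $K(f,t)=t\|f\|$ for $t\le\min_is_i$, and $K(f,t)=\|sf\|$ for $t\ge\max_is_i$.

We need a formula for $K(f,t)$ when $f\ne0$. We write $2\|sh\|=\inf_{a>0}(a+\|sh\|^2/a)$ and $2t\|g\|=\inf_{b>0}(bt^2+\|g\|^2/b)$, and minimize over $h_i+g_i=f_i$ in each coordinate. This gives
\be
\label{Kvar}
2K(f,t)=\min_q\Big\{q(t)+\sum_i\frac{\mu_i}{q(s_i)}\Big\},\qquad \mu_i:=s_i^2f_i^2,
\ee
where $q(x)=a+bx^2$, with $a,b\ge0$ not both zero. The minimum is attained, since the expression tends to infinity as $(a,b)$ tends to zero or to infinity.

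\begin{lemma}
\label{L:key}
For every $f\ne0$ and $t>0$, we have
\be
\label{key}
\sum_i\frac{s_if_i^2}{K(f,s_i)}\min(s_i,t)\le2K(f,t).
\ee
\end{lemma}

\begin{Proof}
We discard the zero coordinates of $f$, write $K:=K(f,\cdot)$, and let $q(x)=a+bx^2$ attain the minimum in \eqref{Kvar}. We claim that there is an index $i$ with
\be
\label{good}
K(s_i)\ge q(s_i)\min(1,t/s_i).
\ee
Let us first deduce the lemma from this claim, by induction on the number of nonzero coordinates. Let $f'$ be obtained from $f$ by setting $f_i=0$. By \eqref{good}, the $i$-th term in \eqref{key} is at most $\mu_i/q(s_i)$. Since $K(f',\cdot)\le K$, the induction hypothesis bounds the sum of the other terms by $2K(f',t)$. This is also true when $f'=0$, as there are then no other terms. Finally, \eqref{Kvar} gives $2K(f',t)+\mu_i/q(s_i)\le2K(t)$.

We now prove the claim. If $b=0$, then $a=\|sf\|$, and \eqref{good} holds at the largest $s_i$. If $a=0$, then $b=\|f\|/t$, and \eqref{good} holds at the smallest $s_i$. So we assume $a,b>0$, and put $\pi_i:=\mu_i/q(s_i)^2$. The derivatives in $a$ and $b$ vanish at the minimum, so that
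$$
\sum_i\pi_i=1,\qquad \sum_i\pi_is_i^2=t^2.
$$
It follows that $\sum_i\mu_i/q(s_i)=\sum_i\pi_iq(s_i)=q(t)$, and hence $K(t)=q(t)$. If some $s_i$ equals $t$, we are done.

Otherwise, both sets $\Lambda_-:=\{i:s_i<t\}$ and $\Lambda_+:=\{i:s_i>t\}$ are nonempty. We define $\pi_\pm$, $x_\pm>0$ and $q_\pm$ by
$$
\pi_\pm:=\sum_{i\in\Lambda_\pm}\pi_i,\qquad \pi_\pm x_\pm^2:=\sum_{i\in\Lambda_\pm}\pi_is_i^2,\qquad q_\pm:=q(x_\pm).
$$
Any competitor $\tilde q$ in \eqref{Kvar} is an affine function of $x^2$, as is $q$. The Cauchy--Schwarz inequality therefore gives
$$
\sum_{i\in\Lambda_\pm}\frac{\mu_i}{\tilde q(s_i)}=\sum_{i\in\Lambda_\pm}\frac{\pi_iq(s_i)^2}{\tilde q(s_i)}\ge\frac{\pi_\pm q_\pm^2}{\tilde q(x_\pm)}.
$$
By \eqref{Kvar}, $K$ is at least the K-functional of a vector in $\R^2$ with weights $x_\pm$ and with $\mu_\pm=\pi_\pm q_\pm^2$. Applying \eqref{Klow} to that vector, we obtain
\be
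\label{two}
K(x_-)^2\ge\pi_-q_-^2+\pi_+q_+^2\frac{x_-^2}{x_+^2},\qquad K(x_+)^2\ge\pi_-q_-^2+\pi_+q_+^2.
\ee

\medskip\noindent
{\bf Case 1:} $q_+/x_+\ge q_-/x_-$. The first inequality in \eqref{two} gives $K(x_-)\ge q(x_-)$. Since $K$ is concave, $q$ is convex, and $K(t)=q(t)$, we have $K\ge q$ on $[x_-,t]$. This interval contains some $s_i$, and \eqref{good} follows.

\medskip\noindent
{\bf Case 2:} $q_+/x_+<q_-/x_-$. The second inequality in \eqref{two} gives
$$
K(x_+)^2\ge\frac{q_+^2}{x_+^2}(\pi_-x_-^2+\pi_+x_+^2)=\frac{t^2q_+^2}{x_+^2}.
$$
The function $tq(x)/x$ is convex and agrees with $K$ at $t$. Hence $K(x)\ge tq(x)/x$ on $[t,x_+]$. This interval also contains some $s_i$, and \eqref{good} follows again.
\end{Proof}

\begin{lemma}
\label{L:finite}
Every finite dimensional Hilbert couple as above satisfies $\gamma(X,Y)\le2$.
\end{lemma}

\begin{Proof}
Fix $f\ne0$ and $\e>0$. We choose finitely many nodes $\tau_k$, in geometric progression with ratio $1+\e$, whose range covers all the $s_i$. Let $S:=(1+\e)IK(f,\cdot)$. By \eqref{interp} and the remark after \eqref{Klow},
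$$
K(f,t)\le S(t)=\sum_k\nu_k\min(\tau_k,t)\le(1+\e)K(f,t),\qquad \nu_k\ge0.
$$
Let $D_k:=\{u:\|su\|\le\tau_k,\ \|u\|\le1\}$. We shall show that
\be
\label{member}
f\in\sum_k2\nu_kD_k.
\ee
This gives an elementary decomposition with constant $2(1+\e)$, and so the lemma follows from Corollary \ref{C:reduce}.

The sum in \eqref{member} is compact and convex. Since $D_k$ is an intersection of two balls, its support function at the vector $sg$ is
$$
\inf_{g=g'+g''}\big(\tau_k\|g'\|+\|sg''\|\big)=K(g,\tau_k).
$$
Thus, it is enough to prove that for every $g\ne0$,
\be
\label{dual}
\sum_is_if_ig_i\le2P,\qquad P:=\sum_k\nu_kK(g,\tau_k).
\ee
Put $v_i:=s_if_i^2/K(f,s_i)$ and $z_i:=s_ig_i^2/K(g,s_i)$. By the Cauchy--Schwarz inequality,
\be
\label{CS}
\sum_is_if_ig_i\le\Big(\sum_iv_iK(g,s_i)\Big)^{1/2}\Big(\sum_iz_iK(f,s_i)\Big)^{1/2}.
\ee
Using $K(f,\cdot)\le S$ and Lemma \ref{L:key} for $g$, we obtain
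$$
\sum_iz_iK(f,s_i)\le\sum_k\nu_k\sum_iz_i\min(s_i,\tau_k)\le2P.
$$
Lemma \ref{L:key} for $f$ gives $\sum_iv_i\min(s_i,t)\le2\sum_k\nu_k\min(\tau_k,t)$ for all $t>0$. By \eqref{interp}, on the finite set of all $s_i$ and $\tau_k$, the function $K(g,\cdot)$ agrees with a nonnegative combination of functions $\min(\cdot,t)$. Hence $\sum_iv_iK(g,s_i)\le2P$ as well. Now \eqref{dual} follows from \eqref{CS}.
\end{Proof}

\subsection{General Hilbert couples}

\begin{theorem}
\label{T:Hilbert}
We have $\gamma_H\le2$.
\end{theorem}

\begin{Proof}
Let $(X,Y)$ be a Hilbert couple, assume \eqref{hyp}, and fix $c>2$. For $N\ge1$, we define two Hilbert norms on $X+Y$ by
$$
\|u\|_{X'}^2:=\inf_{u=h+g}\big(\|h\|_X^2+N^2\|g\|_Y^2\big),\qquad \|u\|_{Y'}^2:=\inf_{u=h+g}\big(N^2\|h\|_X^2+\|g\|_Y^2\big).
$$
Both are equivalent to $K(\cdot,1)$. Let $K'$ be the K-functional of $(X',Y')$, and put $\eta_N(t):=(1+N^{-2}\max(t,1/t)^2)^{1/2}$. The Cauchy--Schwarz inequality gives $K(u,t)\le\eta_N(t)\min(\|u\|_{X'},t\|u\|_{Y'})$. Also $\|\cdot\|_{X'}\le\|\cdot\|_X$ and $\|\cdot\|_{Y'}\le\|\cdot\|_Y$. Therefore
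\be
\label{compare}
K'(u,t)\le K(u,t)\le\eta_N(t)K'(u,t).
\ee

Since the two new norms are equivalent, $K'(f,t)=t\|f\|_{Y'}$ for small $t$ and $K'(f,t)=\|f\|_{X'}$ for large $t$. We cover the remaining interval by a finite geometric progression with ratio $1+\e$. At each of its points, we choose a decomposition of $f$ that attains $K'$ within the factor $1+\e$. Let $E$ be the finite dimensional space spanned by $f$ and these elements, and let $K_E$ be the K-functional of the two norms restricted to $E$. Then $K'\le K_E$ on $E$, and $K_E(f,\cdot)\le(1+\e)^2K'(f,\cdot)$. For small $\e$, Lemma \ref{L:finite} and \eqref{compare} provide $f_n^N\in E$ with
$$
f=\sum_nf_n^N,\qquad K(f_n^N,t)\le c\,\eta_N(t)\phi_n(t).
$$

The space $X+Y$ is isomorphic to a Hilbert space. Hence, along a subsequence of $N\to\infty$, each $f_n^N$ converges weakly to some $f_n$. Norms are weakly lower semicontinuous and $\eta_N(t)\to1$, so $K(f_n,t)\le c\phi_n(t)$. Finally, the bounds $K(f_n^N,1)\le\sqrt2\,c\,\phi_n(1)$ are summable in $n$. Testing against linear functionals and using dominated convergence, we find that $f=\sum_nf_n$.
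\end{Proof}

\section{Lower bounds for the K-divisibility constants}
\label{S:lower}

We now convert the examples of Lemma \ref{L:examples} into couples. The second norm is chosen so that, in the limit, a bound on it forces membership in one of the spaces $X_k$.

Let $X$ be a normed space with a basis $w_1,\dots,w_m$, and let $X_n:={\rm span}\{w_1,\dots,w_n\}$. For $M\ge1$, we denote by $Y_M$ the same vector space with the norm
$$
\Big\|\sum_{j=1}^my_jw_j\Big\|_{Y_M}:=\Big(\sum_{j=1}^mM^{2j}y_j^2\Big)^{1/2}.
$$

\begin{lemma}
\label{L:transfer}
Let $\sigma_0>\dots>\sigma_m=0$, and let $f\in X$ satisfy $E_n(f)\le\sigma_n$ for $0\le n\le m$. If $\gamma(X,Y_M)<c$ for all $M$, then $f=\sum_{k=1}^mg_k$ with $g_k\in X_k$ and $\|g_k\|_X\le c\,\alpha_k$.
\end{lemma}

\begin{Proof}
Let $\vp_n\in X_n$ be best approximants to $f$, so that $\vp_0=0$. There is a $C>0$, independent of $M$, with $\|\vp_n\|_{Y_M}\le CM^n$. We put
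$$
\phi_k(t):=\min(\alpha_k,CM^kt),\quad 1\le k\le m,
$$
and $\phi_k:=0$ for $k>m$. When $M$ is large, the breakpoints $\alpha_k/(CM^k)$ decrease with $k$. Given $t$, let $n$ be the number of breakpoints that exceed $t$. Then
$$
\sum_k\phi_k(t)=\sigma_n+Ct\sum_{k=1}^nM^k\ge\|f-\vp_n\|_X+t\|\vp_n\|_{Y_M}\ge K(f,t).
$$
Hence $f=\sum_{k=1}^mg_k^M$ with $K(g_k^M,\cdot)\le c\phi_k$. In finite dimensions, $K(g,t)$ equals $\|g\|_X$ for large $t$ and $t\|g\|_{Y_M}$ for small $t$. Therefore
$$
\|g_k^M\|_X\le c\,\alpha_k,\qquad \|g_k^M\|_{Y_M}\le cCM^k.
$$
By the first bound, the $g_k^M$ converge to limits $g_k$ along some sequence $M\to\infty$. By the second, the coordinates of $g_k^M$ with index $j>k$ are at most $cC/M$ in absolute value. Thus $g_k\in X_k$.
\end{Proof}

\noindent
{\bf Proof of Theorem \ref{T:main}:} The upper bounds are contained in Theorems \ref{T:upper} and \ref{T:Hilbert}. For the lower bounds, let $\kappa$ be $\rho$, $e$ or $2$. Suppose that $\gamma(X,Y)<c$ for all finite dimensional couples in the corresponding class. We take $X$ and $f$ from Lemma \ref{L:examples}. The couples $(X,Y_M)$ are couples of lattices when $\kappa=e$, and Hilbert couples when $\kappa=2$. So Lemma \ref{L:transfer} applies in all three cases, and \eqref{lower} holds for every $m$ and $\delta$. Letting $m\to\infty$ gives $c\ge\kappa\delta/(e^\delta-1)$. Letting $\delta\to0$ then gives $c\ge\kappa$.
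\hfill$\Box$

\bigskip

In view of Corollary \ref{C:reduce}, the constants $\rho$ and $e$ in Theorem \ref{T:upper} cannot be lowered either. Thus $\rho$ is also the sharp constant in the strong form \eqref{elem} of the fundamental lemma.

\section{Appendix}

\subsection{Proof of Lemma \ref{L:distribute}}

{\bf Step 1: Two majorants.} Fix a set of nodes. We claim that if $\Psi\in\cS_+$ and $\Psi\le\phi+\phi'$ with $\phi,\phi'\in\cC$, then $\Psi=S+S'$, where $S,S'\in\cS_+$, $S\le\phi$ and $S'\le\phi'$.

An inequality between elements of $\cS$ needs to be checked only at the nodes. The set of all $S\in\cS_+$ with $\Psi-I\phi'\le S\le I\phi$ is therefore compact and contains $I\phi$. We choose $S$ in this set to minimize $\sum_jS(t_j)$, and put $S':=\Psi-S\le I\phi'$. By \eqref{interp}, it remains to show that $d_j(S')\ge0$ for all $j$.

This is clear if $d_j(S)=0$. If $d_j(S)>0$, then $S'(t_j)=I\phi'(t_j)$. Indeed, otherwise we could lower $S(t_j)$ slightly and keep the other nodal values. This decreases no coefficient other than $d_j(S)$, so it would contradict minimality. Thus the nonnegative function $I\phi'-S'$ vanishes at $t_j$, and its slope cannot drop there. Hence $d_j(S')\ge d_j(I\phi')\ge0$.

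\medskip\noindent
{\bf Step 2: Finitely many $\psi_i$.} Suppose that there are finitely many $\psi_i(t)=\beta_i\min(t,\tau_i)$, with $0<\beta_i,\tau_i<\infty$. We take the $\tau_i$ as nodes, and put $\Psi:=\sum_i\psi_i$. Repeated use of Step 1 gives
$$
\Psi=S_1+\dots+S_n+S_n',\qquad S_n\le\phi_n,\qquad S_n'\le\sum_{k>n}\phi_k,
$$
with all terms in $\cS_+$. Since $S_n'\to0$, we have $d_j(\Psi)=\sum_nd_j(S_n)$. We define $\theta_{in}:=d_j(S_n)/d_j(\Psi)$, where $t_j=\tau_i$. Then $\sum_n\theta_{in}=1$ and $\sum_i\theta_{in}\psi_i=S_n\le\phi_n$.

\medskip\noindent
{\bf Step 3: The general case.} We may assume that no $\psi_i$ vanishes, and that the $\psi_i$ are indexed by positive integers. We apply Step 2 to the functions $\psi_i^M(t):=\min(\psi_i(t),M,Mt)$, $i\le M$, and obtain numbers $\theta_{in}^M$. Along a subsequence of $M\to\infty$, these converge to limits $\theta_{in}$. Fatou's lemma gives $\sum_i\theta_{in}\psi_i\le\phi_n$. For fixed $i$, we have $\theta_{in}^M\le\phi_n(1)/\psi_i^1(1)$, which is summable in $n$. Hence $\sum_n\theta_{in}=1$ by dominated convergence.
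\hfill$\Box$

\end{document}
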